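\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\fg{\mathfrak{g}}
\newcommand\sE{\mathscr{E}}
\newcommand\sD{\mathscr{D}}
\newcommand\eps{\varepsilon}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\dv{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\dr{\,\frac{dr}{r}}

\begin{document}

\title[Coupled Yang--Mills gradient flows]{Global existence and a priori
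estimates for coupled Yang--Mills gradient flows over four-dimensional
manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a closed Riemannian four-manifold, the gradient flow of a boson coupled
Yang--Mills energy function cannot become singular in finite time unless the
section becomes unbounded. In particular, the Yang--Mills--Higgs and
non-Abelian monopole flows are smooth for all time, for every compact structure
group and all smooth initial data. We deduce this from an explicit a priori
estimate: the curvature at time $t$ is bounded by an iterated exponential of
$t$, and the number of iterations is controlled by the initial energy. The
estimate is new for pure Yang--Mills flow, where it makes Waldron's long-time
existence theorem effective.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove that coupled Yang--Mills gradient flows
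do not form bubbles in finite time in the critical dimension four, and to bound
the rate at which their curvature can grow. Neither result requires small
energy, symmetry, or a complex structure.

Section \ref{subsec:history} places the problem in context. The main theorems
are stated in Section \ref{subsec:main} and their applications in Section
\ref{subsec:applications}. Section \ref{subsec:outline} describes the proof.

\subsection{A brief history of the global existence problem}
\label{subsec:history}
Atiyah and Bott \cite{AB} proposed to study the Yang--Mills energy by means of
its gradient flow. For pure Yang--Mills flow, global existence is due to
Donaldson \cite{Don} for integrable connections over K\"ahler manifolds and to
R\r{a}de \cite{Rade} in dimensions two and three. It fails in dimensions five
and higher \cite{Naito}. In dimension four, Struwe \cite{Struwe} and Schlatter
\cite{Schlatter} constructed weak solutions that are smooth except for finitely
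many possible bubbling times. Such bubbling does occur for the analogous
harmonic map flow \cite{CDY}. For Yang--Mills flow it was excluded under a
symmetry hypothesis by Schlatter, Struwe, and Tahvildar-Zadeh \cite{SST}, and in
general by Waldron \cite{Wal19}. Waldron's proof is by contradiction and does not
state a bound for the growth of the curvature. The curvature can be unbounded as
$t\to\infty$; see \cite{SST,Wal16}.

Less is known for coupled flows. Global existence was proved by Hassell
\cite{Hassell} for Yang--Mills--Higgs flow over $\RR^3$, by Hong \cite{Hong} for
holomorphic pairs over K\"ahler manifolds, and by Hong and Schabrun \cite{HS} for
Seiberg--Witten flow, whose structure group is Abelian. For non-Abelian
Yang--Mills--Higgs flow over a four-manifold, Fang and Hong \cite{FH} obtained
weak solutions with finitely many possible singular points.

Feehan and Maridakis \cite{FM} proved {\L}ojasiewicz--Simon gradient
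inequalities for a wide class of coupled energy functions, with global existence
and convergence of the corresponding flows as a principal motivation
\cite[Section 1.4]{FM}; compare \cite{Feehan}. Their inequalities control a
trajectory once it is close to a critical point. They do not determine whether a
trajectory with arbitrary initial data survives for all time. To our knowledge,
that question has remained open in dimension four.

\subsection{Global existence and a priori estimates}
\label{subsec:main}
We allow a general potential.

\begin{defn}[Boson coupled Yang--Mills energy function and gradient flow]
\label{defn:flow}
Let $(X,g)$ be a closed, smooth Riemannian four-manifold. Let $G$ be a compact
Lie group with an invariant inner product on its Lie algebra $\fg$, and let $P$
be a principal $G$-bundle over $X$. Let $\EE$ be an orthogonal (or unitary)
$G$-module, let $V$ be a Riemannian (or Hermitian) vector bundle with a fixed
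compatible connection, and set $E=V\otimes(P\times_G\EE)$. A \emph{potential} is
a smooth, $G$-invariant function $W$ on the total space of $V\otimes\EE$, and
$W'$ denotes its fiberwise gradient. For a connection $A$ on $P$ and a section
$\Phi$ of $E$, set
\[
\sE(A,\Phi):=\int_X\left(\tfrac12|F_A|^2+\tfrac12|\nabla_A\Phi|^2
+W(\Phi)\right).
\]
The $L^2$ gradient flow of $\sE$ is
\begin{equation}
\label{eq:flow}
\partial_tA=-d_A^*F_A-J,\qquad
\partial_t\Phi=-\nabla_A^*\nabla_A\Phi-W'(\Phi),
\end{equation}
where the \emph{current} $J\in\Omega^1(X;\operatorname{ad}P)$ is defined by
$\langle J,a\rangle=\operatorname{Re}\langle\nabla_A\Phi,a\cdot\Phi\rangle$.
\end{defn}

\begin{mainthm}[Global existence for coupled Yang--Mills gradient flows]
\label{mainthm:global}
For every smooth initial pair, the maximal smooth solution to \eqref{eq:flow},
defined on $[0,T)$, has either $T=\infty$ or
$\sup_{X\times[0,T)}|\Phi|=\infty$. If there is a constant $c\geq0$ such that
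\begin{equation}
\label{eq:confining}
\langle W'(\Phi),\Phi\rangle\geq-c(1+|\Phi|^2)\quad\text{for all }\Phi,
\end{equation}
then $T=\infty$.
\end{mainthm}

Some restriction on $W$ is needed for the last assertion. For $W=-|\Phi|^4$, the
product connection and a non-zero constant section give a solution that blows up
in finite time.

Theorem \ref{mainthm:global} follows from the next result. Write $\exp_N$ for the
$N$-fold iterate of the exponential function.

\begin{mainthm}[A priori estimate for the growth of curvature]
\label{mainthm:estimate}
Let $(A,\Phi)$ be a smooth solution to \eqref{eq:flow} on $X\times[0,T)$, where
$0<T\leq\infty$, and suppose that $|\Phi|\leq K$. Let $E_0\geq1$ obey
\[
E_0\geq2\Big(\sE(A(0),\Phi(0))-\int_X\inf_{|\Psi|\leq K}W(\Psi)\Big).
\]
Then
\begin{equation}
\label{eq:tower}
\sup_X\big(|F_A|+|\nabla_A\Phi|\big)(t)\leq\exp_N\big(C(1+t)\big)
\quad\text{for all }t\in[0,T).
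\end{equation}
Here $N\leq C_0E_0^3$, where $C_0$ depends only on $G$, $\EE$, and the rank of
$V$. The constant $C$ depends in addition on $(X,g)$, $V$, $W$, $K$, $E_0$, and
an upper bound for the left-hand side of \eqref{eq:tower} at $t=0$.
\end{mainthm}

\begin{rmk}[Pure Yang--Mills flow]
Taking $\EE=0$, we obtain \eqref{eq:tower} for every solution to Yang--Mills flow
over a closed four-manifold. We know of no earlier explicit bound for general
initial data. The proof does not use the results of \cite{Wal19} and so also
gives a short proof of its main theorem.
\end{rmk}

\begin{rmk}[Limits of the results]
Iterated exponentials arise in the proof because the curvature of one bubble sets
the rate at which a smaller bubble inside it may shrink. We do not prove that the
number of iterations must grow with $E_0$. We make no claim about uniqueness of
the limit when bubbles form at $t=\infty$. The fermion energy function of
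\cite{FM} is not covered, since its gradient flow is not parabolic.
\end{rmk}

\subsection{Applications}
\label{subsec:applications}
Condition \eqref{eq:confining} holds whenever $W$ is the sum of a non-negative
quartic form and a polynomial of degree at most two in $\Phi$. We normalize the
fiber metrics so that each energy below has the form given in Definition
\ref{defn:flow}.

\begin{maincor}[Global existence for particular flows]
\label{maincor:examples}
Over a closed Riemannian four-manifold $X$, the following flows are smooth for
all time, for all smooth initial data:
\begin{enumerate}
\item The boson coupled flow with $W=-\frac12m|\Phi|^2-\frac12s|\Phi|^4$, where
$m,s\in C^\infty(X)$ and $s\leq0$.
\item Yang--Mills--Higgs flow, with $W$ a positive multiple of
$|\Phi\otimes\Phi^*-\tau\operatorname{id}|^2$ or of $(|\Phi|^2-\tau)^2$.
\item The non-Abelian monopole flow.
\item Pure Yang--Mills flow over the product of $X$ with a flat torus of any
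dimension, for a bundle pulled back from $X$ and torus-invariant initial data.
\end{enumerate}
\end{maincor}

In item (3), $V$ is the bundle of positive spinors and $W$ is a non-negative
quartic form plus curvature terms that are quadratic in $\Phi$. Our arguments are
local, so the factors of $E$ need only be defined locally. In item (4), one
writes the connection as $A+\sum_i\Phi_i\,d\theta^i$ and obtains \eqref{eq:flow}
with $W=\frac12\sum_{i<j}|[\Phi_i,\Phi_j]|^2$.

Combining Theorem \ref{mainthm:global} with the gradient inequality of \cite{FM}
gives the following alternative at infinite time.

\begin{maincor}[Convergence or bubbling at infinite time]
\label{maincor:convergence}
Let $V$ be the product line bundle, $\EE$ be unitary, and
$W=-\frac12m|\Phi|^2-\frac12s|\Phi|^4$ with $s<0$. Every smooth solution to
\eqref{eq:flow} exists for all time and obeys exactly one of the following:
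\begin{enumerate}
\item $(A(t),\Phi(t))$ converges in $C^\infty$ as $t\to\infty$ to a critical
point of $\sE$.
\item There is a constant $c>0$ such that
$\liminf_{t\to\infty}\sup_{x\in X}\int_{B_\varrho(x)}|F_{A(t)}|^2\geq c$ for
every $\varrho>0$.
\end{enumerate}
\end{maincor}

\subsection{Outline of the article}
\label{subsec:outline}
We measure the size of a bubble by the second moment of $|F_A|^2$. In dimension
four the stress-energy tensor is trace-free. For pure Yang--Mills flow, the
moment therefore changes only through dissipation and through a flux across the
surrounding neck. This approach, together with the recognition that it needs
sharp decay rates for both $F_A$ and $d_A^*F_A$ and can absorb one logarithmic
loss, is due to Waldron \cite{Wal19}.

For the coupled flow the total stress-energy tensor is not trace-free, and
$\partial_tA$ is not co-closed. We therefore regard the first equation in
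\eqref{eq:flow} as a Yang--Mills flow with forcing term $J$, about which we know
only the bounds proved in Section \ref{sec:local}. In Section \ref{sec:neck} we
obtain the sharp decay of $d_A^*F_A$ from a borderline Hardy inequality for
co-closed one-forms. The resulting estimate is linear, is integrated in time, and
tolerates the forcing term.

In Section \ref{sec:moment} we show that a bubble of size $\ell$, surrounded by a
neck of outer radius $R$, cannot shrink by a definite factor without spending
either energy $c/\log(R/\ell)$ or time $cR^2/\log(R/\ell)$. No information about
the earlier history of the solution is needed. Since the harmonic series
diverges, the bubble cannot disappear in finite time. In Section
\ref{sec:completion} we make this effective by induction on the amount of energy
that a small ball can hold. Appendix \ref{sec:appendix} contains the proof of
Corollary \ref{maincor:convergence}.

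\subsection{Notation and conventions}
We abbreviate $F=F_A$, $\nabla=\nabla_A$, $\dot A=\partial_tA$, and
\[
u:=d_A^*F=-\dot A-J,\qquad
\mu_t(U):=\int_U|F(t)|^2,\qquad
D(t',t):=\int_{t'}^t\|\dot A\|_{L^2(X)}^2 .
\]
The Laplacian $\Delta=d^*d$ on functions is non-negative. The symbol $\times$
denotes a universal bilinear operation. We write $f\lesssim f'$ if $f\leq Cf'$
with $C$ depending only on $G$, $\EE$, and the rank of $V$. We write
$\lesssim_{E_0}$ if $C$ may also depend on $E_0$, and $f\asymp f'$ if
$f\lesssim f'\lesssim f$.

Once a center is fixed, $r$ is the distance to it, $B_\varrho=\{r<\varrho\}$, and
$\Omega(a,b)=\{a<r<b\}$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ that
equals one on $[0,1]$ and zero on $[2,\infty)$.

\section{Local estimates for coupled Yang--Mills gradient flow}
\label{sec:local}

This section collects the standard local theory in the form that we need.

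\begin{lem}[Short-time existence and continuation]
\label{lem:short}
For smooth initial data, \eqref{eq:flow} has a unique maximal smooth solution. If
its existence time is finite, then $|\Phi|+|F|+|\nabla\Phi|$ is unbounded.
\end{lem}

\begin{proof}
The argument is the same as for pure Yang--Mills flow; see
\cite[Section 6.3]{DK} and \cite{Struwe,HS}. Add to the right-hand side of
\eqref{eq:flow} the infinitesimal gauge transformation $-(d_A\xi,-\xi\Phi)$,
where $\xi=d_A^*(A-A(0))$. The result is a semilinear, strictly parabolic system.
Its solution is converted to a solution of \eqref{eq:flow} by solving an ordinary
differential equation for a gauge transformation. The reverse conversion, by a
parabolic equation, gives uniqueness. If $|\Phi|+|F|+|\nabla\Phi|$ is bounded,
then Bernstein's method bounds all covariant derivatives of $F$ and $\Phi$, and
hence of $\partial_t(A,\Phi)$. The solution then extends smoothly to the final
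time and can be restarted.
\end{proof}

For $c\in(0,1]$, the substitution $g\to c^{-2}g$, $t\to c^{-2}t$,
$\Phi\to c\Phi$, $W\to c^4W(\cdot/c)$ preserves \eqref{eq:flow}, $\sE$, and
$E_0$. By choosing $c$ small, we may assume the following in the proof of Theorem
\ref{mainthm:estimate}.

\begin{hyp}[Normalization]
\label{hyp:normal}
The injectivity radius of $X$ exceeds one. In normal coordinates on any unit ball
we have $|g_{ij}-\delta_{ij}|\leq r^2/10$ and $|\partial g_{ij}|\leq r$. The
curvatures of $TX$ and $V$ and their first covariant derivatives are bounded by
one. Along the solution,
\[
|\Phi|\leq1,\qquad|W'(\Phi)|\leq1,\qquad
|\nabla(W'(\Phi))|\leq1+|\nabla\Phi|.
\]
\end{hyp}

Hypothesis \ref{hyp:normal} is in force through Proposition \ref{prop:loss}. The
energy identity for \eqref{eq:flow} gives
\begin{equation}
\label{eq:energy}
\mu_t(X)\leq E_0\quad\text{and}\quad D(0,t)\leq E_0 .
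\end{equation}

We have $|J|\lesssim|\nabla\Phi|$ and $|d_AJ|\lesssim|\nabla\Phi|^2+|F|+1$. From
$\partial_tF=d_A\dot A$ and the Bochner--Weitzenb\"ock formula, we obtain, in the
weak sense,
\begin{equation}
\label{eq:bochner}
(\partial_t+\Delta)|F|\lesssim|F|^2+|\nabla\Phi|^2+1,\qquad
(\partial_t+\Delta)|\nabla\Phi|\lesssim(|F|+1)|\nabla\Phi|+1 .
\end{equation}
In the second inequality, the term $u\cdot\Phi$ that comes from commuting
$\nabla$ with $\nabla^*\nabla$ cancels the one contained in $\dot A\cdot\Phi$.
Consequently, $h:=|F|+|\nabla\Phi|+1$ obeys
\begin{equation}
\label{eq:h}
(\partial_t+\Delta)h\lesssim h^2 .
\end{equation}

The one-form $u$ obeys $d_A^*u=0$ and
$\partial_tu=d_A^*d_A\dot A+F\times\dot A$. Hence, for any smooth function
$f(t,x)$,
\begin{multline}
\label{eq:u}
\frac12\frac{d}{dt}\int f^2|u|^2
+\int\big(|\nabla(fu)|^2-|\nabla f|^2|u|^2\big)\\
=\int f\,\partial_tf\,|u|^2
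+\int f^2\langle u,F\times u+\Ric\times u+F\times J\rangle
-\int\langle d_AJ,d_A(f^2u)\rangle .
\end{multline}

For any Lipschitz function $\varphi(t,x)$, integration by parts gives
\begin{equation}
\label{eq:weighted}
\frac{d}{dt}\int\varphi|F|^2
=\int\partial_t\varphi\,|F|^2+2\int\varphi\langle u,\dot A\rangle
-2\int\langle\iota_{\nabla\varphi}F,\dot A\rangle .
\end{equation}
If $\varphi$ is smooth in $x$, then the Bianchi identity yields
\begin{equation}
\label{eq:stress}
\int\langle\iota_{\nabla\varphi}F,u\rangle=\int\langle\nabla^2\varphi,S\rangle,
\qquad S_{ij}:=\langle\iota_iF,\iota_jF\rangle-\tfrac12g_{ij}|F|^2 .
\end{equation}
The tensor $S$ is trace-free because $X$ has dimension four.

\begin{lem}[Local energy inequalities]
\label{lem:local}
Let $\varrho\leq1/4$ and $t'\leq t$, and set $\tau=t-t'$ and $D=D(t',t)$. Then
\begin{align}
\label{eq:morrey}
\int_{t'}^t\int_{B_\varrho}|\nabla\Phi|^2&\lesssim\varrho^4+\varrho^2\tau,\\
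\label{eq:speed}
\mu_t(B_\varrho)-\mu_{t'}(B_{2\varrho})
&\lesssim D+\varrho^{-1}\sqrt{E_0D\tau}+\varrho^4+\varrho^2\tau .
\end{align}
Inequality \eqref{eq:speed} also holds with $\mu_t$ and $\mu_{t'}$ interchanged.
\end{lem}

\begin{proof}
For \eqref{eq:morrey}, integrate the identity
\begin{equation}
\label{eq:Phi2}
\tfrac12(\partial_t+\Delta)|\Phi|^2=-|\nabla\Phi|^2-\langle W'(\Phi),\Phi\rangle
\end{equation}
against $\chi(r/\varrho)$ and move the derivatives onto the cutoff function. For
\eqref{eq:speed}, take $\varphi=\chi(r/\varrho)$ in \eqref{eq:weighted} and use
$|u|\leq|\dot A|+|J|$ and \eqref{eq:morrey}.
\end{proof}

Write $P_\varrho(z,t)=\bar B_\varrho(z)\times[t-\varrho^2,t]$. We shall use
Moser's mean value inequality: if $f\geq0$ obeys
$(\partial_t+\Delta)f\lesssim\varrho^{-2}f+k$ on $P_\varrho(z,t)$, with $k$
constant, then
\begin{equation}
\label{eq:mean}
f(z,t)\lesssim\Big(\varrho^{-6}\int_{P_\varrho(z,t)}f^2\Big)^{1/2}+k\varrho^2 .
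\end{equation}

\begin{lem}[Regularity under a small curvature hypothesis]
\label{lem:regularity}
There are positive constants $\eps_0$ and $\varrho_0$, depending only on $G$,
$\EE$, and the rank of $V$, with the following property. If
$\varrho\leq\varrho_0$ and $\mu_{t'}(B_\varrho(z))\leq\eps\leq\eps_0$ for all
$t'\in[t-\varrho^2,t]$, then
\begin{equation}
\label{eq:pointwise}
|F|\lesssim\sqrt\eps\,\varrho^{-2}+1\quad\text{and}\quad
|\nabla\Phi|\lesssim\varrho^{-1}\quad\text{on }P_{\varrho/2}(z,t),
\end{equation}
and
\begin{equation}
\label{eq:caccioppoli}
\varrho^2\int_{B_{\varrho/4}(z)}|u(t)|^2
\lesssim\int_{P_\varrho(z,t)}|\dot A|^2+\varrho^4 .
\end{equation}
\end{lem}

\begin{proof}
Choose $\sigma\in[0,\varrho)$ to maximize
$(\varrho-\sigma)^2\max_{P_\sigma(z,t)}h$. Let $H$ be the maximum of $h$ on
$P_\sigma(z,t)$, attained at $(z',t')$. Suppose that $(\varrho-\sigma)^2H\geq4$,
and set $\lambda=H^{-1/2}$. Then $h\leq4H$ on $P_\lambda(z',t')$. By
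\eqref{eq:h}, \eqref{eq:mean}, and \eqref{eq:morrey},
\[
H^2\lesssim\lambda^{-6}(\lambda^2\eps_0+\lambda^4)\leq H^2(\eps_0+\varrho_0^2).
\]
This is impossible for small $\eps_0$ and $\varrho_0$. Thus
$h\lesssim\varrho^{-2}$ on $P_{3\varrho/4}(z,t)$.

Applying \eqref{eq:mean} to the second inequality in \eqref{eq:bochner} and using
\eqref{eq:morrey} gives the bound for $|\nabla\Phi|$. Applying it next to the
first inequality gives the bound for $|F|$. On $P_{\varrho/2}(z,t)$ we now have
$|J|\lesssim\varrho^{-1}$ and $|F|+|d_AJ|\lesssim\varrho^{-2}$. Inequality
\eqref{eq:caccioppoli} follows by taking $f$ in \eqref{eq:u} to be a cutoff
function for that cylinder.
\end{proof}

\section{Decay estimates in a neck}
\label{sec:neck}

We now prove that the parts of $F$ and $u$ generated inside a neck decay like
$r^{-4}$ and $r^{-3}$, respectively, with no loss in the exponents.

Let $C_1$ be four times the implicit constant in \eqref{eq:pointwise}. In what
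follows, $\eps_1>0$ is small enough for the finitely many requirements imposed in
this section. It depends only on $G$, $\EE$, and the rank of $V$.

\begin{defn}[Necks and envelopes]
An annulus $\Omega(a,b)$ with $100a\leq b\leq\sqrt{\eps_1}$ is a \emph{neck} at
time $t$ if $r^2|F(t)|\leq\eps_1$ and $r|\nabla\Phi(t)|\leq C_1$ on it. An
\emph{envelope} is a smooth function $\eta$ on $[a,b]$ such that
\[
r^2\leq\eta(r)\leq\eps_1,\qquad|r\eta'(r)|\leq\eta(r),\qquad
r^2|F(t)|\leq\eta(r)\ \text{ on }\Omega(a,b).
\]
The envelope is \emph{summable} if $\int_a^b\eta\,dr/r\leq\eps_1$.
\end{defn}

The constant function $\eps_1$ is always an envelope. On a neck we have
\begin{equation}
\label{eq:J}
|J|\lesssim r^{-1}\quad\text{and}\quad|d_AJ|\lesssim r^{-2}.
\end{equation}
When a neck has been specified, $\|\cdot\|_\varrho$ denotes the $L^2$ norm over
$\Omega(a,b)\cap\Omega(\varrho/e,e\varrho)$. We also set
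$k_\gamma(\varrho,r):=\min\{\varrho/r,r/\varrho\}^\gamma$ and $s=\log r$.

\begin{lem}[Trivialization over a neck]
\label{lem:gauge}
If $\eta$ is an envelope at time $t$, then $P$ has a trivialization over
$\Omega(a,b)$ in which $|A(t)|\lesssim\eta(r)/r$.
\end{lem}

\begin{proof}
We work on the cylinder with coordinate $s$, where $|F|\lesssim\eta$. Cover $S^3$
by two overlapping caps. The product of a cap with an interval of bounded length
is diffeomorphic to a convex domain, on which a radial gauge gives
$|A|\lesssim\eta$.

If two such trivializations have a connected overlap of bounded diameter, then
their transition function has derivative $O(\eta)$. After multiplication by a
constant it has the form $\exp\xi$ with $|\xi|+|d\xi|\lesssim\eta$. Cutting off
$\xi$ joins the two trivializations. We first join the two caps and then join
consecutive segments of the cylinder. The segments form a chain, so the constants
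can be chosen one after another.
\end{proof}

\subsection{Decay of the curvature}

\begin{lem}[Elliptic decay estimate]
\label{lem:elliptic}
Let $\eta$ be an envelope on the neck $\Omega(a,b)$ at time $t$. For $\gamma=3/2$
and $a\leq\varrho\leq b$,
\begin{equation}
\label{eq:elliptic}
\|F\|_\varrho\lesssim\eta(a)\Big(\frac a\varrho\Big)^\gamma
+\eta(b)\Big(\frac\varrho b\Big)^\gamma
+\int_0^\infty k_\gamma(\varrho,r)\,r\|u\|_r\dr .
\end{equation}
If $\eta$ is summable, then \eqref{eq:elliptic} holds with $\gamma=2$.
\end{lem}

\begin{proof}
First let $\Theta$ be a compactly supported two-form on Euclidean
$\RR^4\setminus\{0\}$. By conformal invariance, its self-dual and anti-self-dual
parts correspond to paths $v(s)$ of one-forms on $S^3$ that obey
\[
\partial_sv\mp\curl v=f_1,\qquad d^*v=f_2,
\]
where $|f_1|+|f_2|\lesssim r^3(|d\Theta|+|d^*\Theta|)$. The exact part of $v$ is
bounded in $L^2(S^3)$ by $f_2$. On co-closed one-forms, the eigenvalues of
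$\curl$ are $\pm2,\pm3,\dots$. We integrate each eigenmode in the direction in
which it decays and then apply interior elliptic estimates. With
$U(\varrho):=\|\Theta\|_\varrho+\varrho\|\partial\Theta\|_\varrho$, this gives
\[
U(\varrho)\lesssim\int_0^\infty k_2(\varrho,r)\,
r\big(\|d\Theta\|_r+\|d^*\Theta\|_r\big)\dr .
\]

Now use normal coordinates and the trivialization of Lemma \ref{lem:gauge}. Let
$\Theta$ be $F$ multiplied by a cutoff function supported in $\Omega(a,b)$ and
equal to one on $\Omega(ea,b/e)$. We have $d_AF=0$ and $d_A^*F=u$, and the metric
errors are bounded using $r^2\leq\eta$. Hence
\[
U(\varrho)\lesssim\eta(a)k_2(\varrho,a)+\eta(b)k_2(\varrho,b)
+\int_0^\infty k_2(\varrho,r)\big(r\|u\|_r+\eta(r)U(r)\big)\dr,
\]
where $\eta$ is extended by constants to $[a/e,eb]$ and by zero beyond. We
iterate this inequality. The resulting series converges because
\[
\int k_2(\varrho,r)\eta(r)k_{3/2}(r,r')\dr\lesssim\eps_1k_{3/2}(\varrho,r').
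\]
If $\eta$ is summable, then $k_2(\varrho,r)k_2(r,r')\leq k_2(\varrho,r')$ shows
that the same bound holds with $k_2$ in place of $k_{3/2}$. This proves
\eqref{eq:elliptic} away from the ends of the neck. Near the ends it follows from
$r^2|F|\leq\eta$.
\end{proof}

By \eqref{eq:J} we have $\|u\|_r\lesssim\|\dot A\|_r+r$. On any neck, Lemma
\ref{lem:elliptic} therefore gives
\begin{equation}
\label{eq:rough}
\|F\|_\varrho\lesssim\Big(\frac a\varrho\Big)^{3/2}
+\Big(\frac\varrho b\Big)^{3/2}
+\int_0^\infty k_{3/2}(\varrho,r)\,r\|\dot A\|_r\dr .
\end{equation}

\subsection{A borderline Hardy inequality}
For a scalar function, the inequality below fails as soon as $\beta>1$. The
divergence constraint extends its range to $\beta=2$. Improvements of Hardy's
inequality for divergence-free fields are known from work of Costin and Maz'ya
\cite{CM}; we need a version with a variable exponent and a connection.

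\begin{lem}[Hardy inequality with a divergence constraint]
\label{lem:hardy}
There are constants $\gamma_0>0$ and $C_2\geq1$ with the following property. Let
$\eta$ be an envelope on a neck, and let $\beta=2-m$ be a smooth function of $s$
such that $C_2\eta\leq m\leq11/4$ and $|\partial_sm|\leq\gamma_0$. Then every
$\operatorname{ad}P$-valued one-form $v$ with compact support in the neck obeys
\[
\int m\Big(|\nabla v|^2+\frac{|v|^2}{r^2}\Big)
\leq C_2\int\Big(|\nabla v|^2-\beta^2\frac{|v|^2}{r^2}\Big)
+C_2^2\int\Big|d_A^*v+\frac\beta rv(\partial_r)\Big|^2 .
\]
\end{lem}

\begin{proof}
In the trivialization of Lemma \ref{lem:gauge}, replacing the metric and the
connection by flat ones changes each integrand by
$O(\eta)(|\partial v|^2+r^{-2}|v|^2)$. We shall prove the flat inequality with
fixed constants. The errors are then absorbed when $m/\eta$ is large enough, and
we increase $C_2$ accordingly. In the flat case we may assume that $v$ is an
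$\RR^4$-valued function.

Regard $z=rv$ as a function of $(s,\theta)\in\RR\times S^3$. The two integrals on
the right-hand side become
\[
Q(z)=\int\big(|\partial_sz|^2+|\nabla_\theta z|^2+(1-\beta^2)|z|^2\big)
\quad\text{and}\quad\int|\sD z|^2,
\]
where $\sD z=\theta\cdot(\partial_s-1-\beta)z+\dv_\theta z$. Let
$Y\subset L^2(S^3;\RR^4)$ be spanned by the fields $w$ and
$4(\theta\cdot w)\theta-w$, for $w\in\RR^4$. This is the isotypic component of
the standard representation of $\operatorname{SO}(4)$. By equivariance, both
quadratic forms respect the splitting $Y\oplus Y^\perp$.

Elements of $Y^\perp$ have mean zero, so
$\int_{S^3}|\nabla_\theta z|^2\geq3\int_{S^3}|z|^2$. Since
$4-\beta^2=m(2+\beta)\geq m$, the desired inequality holds on $Y^\perp$.

On $Y$, it suffices to consider
$z=z_0(s)w+z_2(s)(4(\theta\cdot w)\theta-w)$ with $|w|=1$. The second field is
harmonic of degree two and has mean square three. Up to a constant factor,
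\[
Q(z)=\int\Big(|z_0'|^2+(1-\beta^2)|z_0|^2
+3|z_2'|^2+3(9-\beta^2)|z_2|^2\Big)ds,
\]
and
\[
\sD z=\big((\partial_s-1-\beta)z_0+3(\partial_s+3-\beta)z_2\big)\,\theta\cdot w .
\]
Suppose that $\beta\in[-3/4,2]$ is constant, and take the Fourier transform in
$s$. At frequency $\xi$, the kernel of the symbol of $\sD$ is spanned by
$(z_0,z_2)=(3(3-\beta+i\xi),\,1+\beta-i\xi)$. On this vector, the symbol of $Q$
equals
\[
3\big(4\xi^4+(40-16\beta)\xi^2+4(1+\beta)(3-\beta)(3-2\beta+\beta^2)\big)>0 .
\]
For $|\xi|\geq3$, the symbol of $Q$ is itself bounded below by a multiple of
$\xi^2$. By compactness there are constants $c,C>0$, independent of $\beta$, such
that $Q(z)+C\|\sD z\|_{L^2}^2\geq c\|z\|_{H^1}^2$ on $Y$.

For variable $\beta$, choose functions $\psi_i(s)$ with $\sum\psi_i^2=1$,
supported on intervals of length $L$, and freeze $\beta$ on each interval. The
errors are bounded by a multiple of $(L^{-2}+\gamma_0L)\|z\|_{L^2}^2$. They are
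absorbed by choosing $L$ large and then $\gamma_0$ small.
\end{proof}

\subsection{Decay of the gradient}

\begin{prop}[Time-integrated decay of $d_A^*F_A$]
\label{prop:gradient}
Let $I=[t_0-b^2,t_0]$ and $I'=[t_0-2b^2,t_0]$. Suppose that $\Omega(a,b)$ is a
neck at all times in $I'$, with a summable envelope $\eta$ that is independent of
time. Set $D_u:=\int_{I'}\int_{\Omega(a,b)}|u|^2$. Then, for all $\varrho>0$,
\begin{equation}
\label{eq:gradient}
\int_I\|u\|_\varrho^2\,dt\lesssim
D_u\Big(\frac{a^2}{\varrho^2}+\frac{\varrho^3}{b^3}\Big)+b^2\varrho^2 .
\end{equation}
\end{prop}

\begin{proof}
The estimate is trivial unless $e^2a\leq\varrho\leq b/e^2$. Fix a smooth,
non-decreasing function $m_0:\RR\to(0,5/2]$ with $|m_0'|\leq\gamma_0/2$, equal to
$e^{s/2}$ for very negative $s$ and to $5/2$ for $s\geq0$. Set
\[
m:=C_3\eta+m_0(s-\log\varrho),\qquad\beta:=2-m,
\]
where $C_3\geq C_2$ is a constant fixed below. For small $\eps_1$, the function
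$m$ obeys the hypotheses of Lemma \ref{lem:hardy}. Define $\omega(r)$ by
$\partial_s\log\omega=\beta$ and $\omega(\varrho)=\varrho^2$. Because $\eta$ is
summable,
\begin{equation}
\label{eq:omega}
\omega^2\asymp\min\{r^4,\varrho^5/r\}\quad\text{and}\quad
m\gtrsim\min\{1,(r/\varrho)^{1/2}\}.
\end{equation}

Let $\psi(r)$ be a cutoff function supported in $\Omega(a,b)$ and equal to one
outside $Z:=\Omega(a,ea)\cup\Omega(b/e,b)$, with $|\psi'|\lesssim1/r$. Let
$\zeta(t)$ vanish at $t_0-2b^2$ and equal one on $I$, with
$|\zeta'|\lesssim b^{-2}$. Put $f=\zeta\psi\omega$ and $v=fu$. Since $d_A^*u=0$,
\[
\Big|d_A^*v+\frac\beta rv(\partial_r)\Big|^2
+\Big||\nabla f|^2|u|^2-\beta^2\frac{|v|^2}{r^2}\Big|
\lesssim\frac{\omega^2}{r^2}|u|^2\,1_Z .
\]
Integrate \eqref{eq:u} over $I'$ and discard the non-negative term at $t_0$. By
Lemma \ref{lem:hardy} and \eqref{eq:J},
\begin{multline*}
\iint m\Big(|\nabla v|^2+\frac{|v|^2}{r^2}\Big)\\
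\lesssim\iint\Big(\eta\frac{|v|^2}{r^2}+\frac{\omega^2}{r^2}|u|^21_Z
+\frac{\omega}{b^2}|u||v|
+\frac{\omega}{r^2}\Big(|\nabla v|+\frac{|v|}r\Big)\Big).
\end{multline*}
We fix $C_3$ large enough to absorb the first term on the right. Young's
inequality, applied to the last two terms, then gives
\[
\iint m\frac{|v|^2}{r^2}\lesssim
\iint\Big(\frac{\omega^2}{r^2}1_Z+\frac{r^2\omega^2}{b^4m}\Big)|u|^2
+b^2\int_a^b\frac{\omega^2}m\dr .
\]
By \eqref{eq:omega}, the right-hand side is bounded by a multiple of
$D_u(a^2+\varrho^5b^{-3})+b^2\varrho^4$. The left-hand side is bounded below by a
multiple of $\varrho^2\int_I\|u\|_\varrho^2$.
\end{proof}

\section{Persistence of the second moment}
\label{sec:moment}

The following proposition is the main step in the proof of Theorem
\ref{mainthm:estimate}. It assumes nothing about the solution inside the inner
boundary of the neck, beyond the global energy bound.

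\begin{prop}[Persistence of the second moment]
\label{prop:moment}
For every $\theta\in(0,1)$ there are constants $\Lambda\geq1$ and $\kappa>0$,
depending on $\theta$ and $E_0$, with the following property. Suppose that
$\Omega(\ell,R)$ is a neck at all times in $[t_1,t_2]$, with $\ell\leq\kappa R$.
Set $y=\log(R/\ell)$, $\tau=t_2-t_1$, and $D=D(t_1,t_2)$. If
\begin{equation}
\label{eq:budget}
y\big(D+\tau/R^2\big)\leq\kappa,
\end{equation}
then
\[
\int_{B_{\ell/\theta}}r^2|F(t_1)|^2\leq
\int_{B_{\Lambda\ell}}r^2|F(t_2)|^2+\theta\ell^2 .
\]
\end{prop}

\begin{proof}
We choose $\Lambda\geq\theta^{-2}$ large and then $\kappa$ small in terms of
$\Lambda$. Implicit constants are independent of both.

\setcounter{step}{0}
\begin{step}[Construction of an envelope]
Let $p(r)^2:=\int_{t_1}^{t_2}\|\dot A\|_r^2\,dt$, with norms taken on
$\Omega(\ell,R)$. Then $\int p^2\,dr/r\leq2D$ and so
$\int p\,dr/r\lesssim\sqrt{yD}\leq\sqrt\kappa$. Define
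\[
\eta(\varrho):=C_4\Big(\Big(\frac\ell\varrho\Big)^{1/2}
+\Big(\frac\varrho R\Big)^{1/2}
+\int_0^\infty k_{1/2}(\varrho,r)p(r)\dr\Big).
\]
Let $2\ell\leq\varrho\leq R/2$ and $t_1+\varrho^2\leq t\leq t_2$. On the neck,
\eqref{eq:bochner} gives $(\partial_t+\Delta)|F|\lesssim r^{-2}|F|+r^{-2}$. By
\eqref{eq:mean}, on the sphere of radius $\varrho$ we have
\[
\varrho^2|F(t)|\lesssim
\Big(\varrho^{-2}\int_{t-\varrho^2}^t\|F\|_\varrho^2\Big)^{1/2}+\varrho^2 .
\]
Insert \eqref{eq:rough}, and use Minkowski's inequality and
$(r/\varrho)k_{3/2}\leq k_{1/2}$. For a suitable constant $C_4\geq1$, we obtain
$\varrho^2|F(t)|\leq\eta(\varrho)$. Moreover, for $\ell\leq a\leq b\leq R$,
\begin{equation}
\label{eq:etasum}
\int_a^b\eta\dr\lesssim(\ell/a)^{1/2}+(b/R)^{1/2}+\sqrt\kappa .
\end{equation}
Fix $\ell'\asymp\ell$, a large enough multiple of $\ell$. If
$100\ell'\leq b\leq\sqrt\tau$, then $\eta$ is a summable envelope on
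$\Omega(\ell',b)$ at all times $t\in[t_1+b^2,t_2]$.
\end{step}

\begin{step}[Choice of the weight]
Let $d(t)=\min\{t-t_1,t_2-t\}$ and define
\begin{gather*}
\rho(t):=\max\{\Lambda\ell,\sqrt{d(t)}/10\},\qquad
\sigma(\varrho):=\eta(\varrho)+\frac{\sqrt\kappa}y+y\varrho^2,\\
r_*(t):=(\ell\rho(t))^{1/2}\,\sigma(\rho(t))^{-1/4},\qquad
\varphi(t,x):=r^2\chi(r/r_*(t)).
\end{gather*}
Our choices of $\Lambda$ and $\kappa$ ensure that
$(\ell/\rho)^{1/2}\leq\sigma(\rho)\leq1$. Therefore
\begin{equation}
\label{eq:rstar}
\Lambda^{1/2}\ell\leq r_*\leq\Lambda^{-3/8}\rho .
\end{equation}
We also have $|\partial_t\log r_*|\lesssim\rho^{-2}$. Hence $\partial_t\varphi$
is bounded and supported in $\Omega(r_*,2r_*)$. Write
$\mathsf M(t):=\int\varphi|F|^2$. By \eqref{eq:rstar}, it suffices to prove that
$\mathsf M(t_1)\leq\mathsf M(t_2)+\theta\ell^2$.
\end{step}

\begin{step}[Times near the endpoints]
The set where $d(t)\leq100\Lambda^2\ell^2$ has length at most
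$200\Lambda^2\ell^2$. On it, $\varphi$ is independent of $t$ and supported in
$B_{\Lambda\ell}$. By \eqref{eq:weighted} and \eqref{eq:morrey}, the total
variation of $\mathsf M$ on this set is bounded by a multiple of
\[
\Lambda^2\ell^2\big(D+\Lambda^4\ell^4+\sqrt{E_0D}\big).
\]
This is at most $\theta\ell^2/2$ when $\kappa$ is small.
\end{step}

\begin{step}[Decay estimates at the remaining times]
Cover the remaining times by intervals $I=[t_0-\rho^2,t_0]$, where
$\rho=\rho(t_0)=\sqrt{d(t_0)}/10$. We can arrange that the doubled intervals
$I'=[t_0-2\rho^2,t_0]$ have bounded overlap, and that boundedly many intervals
have $\rho$ in any given dyadic range. Thus there are $O(y)$ intervals. If $D_I$
is the integral of $\|\dot A\|_{L^2(X)}^2$ over $I'$, then $\sum_ID_I\lesssim D$.

Fix $I$. Write $\sigma=\sigma(\rho)$ and $r_*=r_*(t_0)$, so that
$r_*(t)\asymp r_*$ on $I$, and set
\[
\eps_I:=\sigma+D_I/\sigma .
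\]
By Step 1, Proposition \ref{prop:gradient} applies to $\Omega(\ell',\rho)$, with
$D_u\lesssim D_I+\rho^4$. It gives
\begin{equation}
\label{eq:uI}
\int_I\|u\|_r^2\,dt\lesssim
D_u\Big(\frac{\ell^2}{r^2}+\frac{r^3}{\rho^3}\Big)+\rho^2r^2 .
\end{equation}
Now apply Lemma \ref{lem:elliptic} with $\gamma=2$ at each time in $I$, take the
$L^2$ norm in time, and insert \eqref{eq:uI}. For $\ell'\leq r\leq\rho$, we obtain
\begin{equation}
\label{eq:FI}
\Big(\int_I\|F\|_r^2\,dt\Big)^{1/2}\lesssim
\frac{\rho\ell^2}{r^2}+\frac{qr^2}\rho+\ell\sqrt{D_u},
\qquad q:=\eta(\rho)+y\rho^2+\sqrt{D_u}.
\end{equation}
The factor $y$ comes from the last term in \eqref{eq:uI}. The definitions imply
\begin{equation}
\label{eq:bookkeeping}
r_*^4=\frac{\ell^2\rho^2}\sigma,\qquad y\rho^2\leq\sigma\leq1,\qquad
\frac{q^2+D_u+\rho^4}\sigma\lesssim\eps_I .
\end{equation}
\end{step}

\begin{step}[Variation of the moment on one interval]
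Substitute $\dot A=-u-J$ in \eqref{eq:weighted} and apply \eqref{eq:stress}. On
$B_{r_*(t)}$ we have $\nabla^2\varphi=2g+O(r^2)$, and the term $2g$ contributes
nothing because $S$ is trace-free. Hence
\[
|\mathsf M'(t)|\lesssim\int_{\Omega(r_*(t),2r_*(t))}|F|^2
+\int_{B_{2r_*(t)}}\big(r^2|u|^2+r^2|J|^2+r|J||F|+r^2|F|^2\big).
\]
We integrate each term over $I$ and simplify using \eqref{eq:bookkeeping}.

By \eqref{eq:FI} with $r\asymp r_*$, the first term contributes at most a
multiple of
\[
\ell^2\big(\sigma+q^2/\sigma+D_u\big)\lesssim\ell^2\eps_I .
\]

For $r^2|u|^2$, we use \eqref{eq:morrey} on $B_{\ell'}$ and \eqref{eq:uI} outside
that ball. The contribution is at most a multiple of
\[
\ell^2(D_I+\ell^2\rho^2)+D_u\Big(y\ell^2+\frac{r_*^5}{\rho^3}\Big)+\rho^2r_*^4
\lesssim\ell^2(\eps_I+yD_I).
\]

By \eqref{eq:morrey}, the term $r^2|J|^2$ contributes at most a multiple of
$r_*^4\rho^2\lesssim\ell^2\eps_I$.

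On $B_{\ell'}$, the last two terms contribute at most a multiple of
$E_0\ell^2\rho^2$, by \eqref{eq:energy} and \eqref{eq:morrey}. Outside that ball
they are pointwise bounded by a multiple of $|F|$. The integral of $|F|$ over $I$
and a dyadic annulus of radius $r$ is at most a multiple of $r^2\rho$ times the
left-hand side of \eqref{eq:FI}. Summing over dyadic radii, we obtain at most a
multiple of
\[
y\rho^2\ell^2+qr_*^4+\rho r_*^2\ell\sqrt{D_u}
=\ell^2\Big(y\rho^2+\frac{q\rho^2}\sigma+\rho^2\sqrt{D_u/\sigma}\Big)
\lesssim\ell^2\eps_I .
\]

In total, $\int_I|\mathsf M'|\lesssim_{E_0}\ell^2(\eps_I+yD_I)$.
\end{step}

\begin{step}[Summation]
All the values of $\rho$ lie in $[\Lambda\ell,\sqrt\tau]$. By \eqref{eq:etasum}
and \eqref{eq:budget},
\[
\sum_I\sigma\lesssim\Lambda^{-1/2}+(\sqrt\tau/R)^{1/2}+\sqrt\kappa+y\tau
\lesssim\Lambda^{-1/2}+\kappa^{1/4}.
\]
Since $\sigma\geq\sqrt\kappa/y$, we also have
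$\sum_I(D_I/\sigma+yD_I)\lesssim yD/\sqrt\kappa\leq\sqrt\kappa$. The total
variation of $\mathsf M$ over all the intervals is therefore at most
$\theta\ell^2/2$, provided that $\Lambda$ is large and $\kappa$ is small.
\end{step}

Together with Step 3, this completes the proof of Proposition \ref{prop:moment}.
\end{proof}

\section{Completion of the proofs of Theorems \ref{mainthm:global} and
\ref{mainthm:estimate}}
\label{sec:completion}

\subsection{Loss of concentration at smaller scales}
Fix $\eps\in(0,\eps_0/3]$, small compared with $\eps_1^2$ and independent of
$E_0$. For a solution on $X\times[0,T]$, set
\[
\mathfrak m(R):=\max_{t\in[0,T],\,x\in X}\mu_t(B_R(x)).
\]

\begin{prop}[Loss of concentration]
\label{prop:loss}
There are positive constants $\delta\asymp1/E_0$, $R_0=R_0(E_0)$, and
$C_5=C_5(E_0)$ with the following property. Suppose that $D(0,T)\leq\delta$, that
$R\leq R_0$, and that $\mu_t(B_R(x))\leq\eps$ for all $x\in X$ and
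$t\leq\min\{T,R^2\}$. If $\mathfrak m(R)>3\eps$, then
\[
\mathfrak m(R')\leq\mathfrak m(R)-\frac\eps8,\qquad\text{where }\
\frac1{R'}=\exp\exp\Big(\frac{C_5(1+T)}{R^2}\Big).
\]
\end{prop}

\begin{proof}
Write $\mathfrak m=\mathfrak m(R)$. Suppose to the contrary that
$\mu_{t_*}(B_{R'})>\mathfrak m-\eps/8$ for some time $t_*$ and some center. This
center remains fixed throughout the proof. We shall follow the concentration
backward in time. Set
\[
R_1:=\frac{R^3}{1+T},\qquad R_2:=R_1^2 .
\]

\setcounter{step}{0}
\begin{step}[A nearly maximal concentration is surrounded by a neck]
Suppose that $t\geq R^2$, $\ell\leq R_2$, and
\begin{equation}
\label{eq:heavy}
\mu_t(B_\ell)\geq\mathfrak m-\eps .
\end{equation}
Let $z$ be a point at distance $4\varrho\in[4\ell,R/2]$ from the center, and let
$t'\in[t-\varrho^2,t]$. By \eqref{eq:speed}, we have
$\mu_{t'}(B_{2\varrho})\geq\mathfrak m-2\eps$, provided that $E_0\delta$ and
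$R_0$ are small. Since $B_\varrho(z)\subset B_R\setminus B_{2\varrho}$, the
definition of $\mathfrak m$ gives $\mu_{t'}(B_\varrho(z))\leq2\eps$. Lemma
\ref{lem:regularity} now shows that $\Omega(4\ell,R/2)$ is a neck at time $t$.

Let $a=4\ell$ and $100a\leq b\leq R/2$. Summing \eqref{eq:caccioppoli} over a
cover of $\Omega(a,b)$ with bounded overlap gives
\[
\int_{\Omega(a,b)}r^2|u(t)|^2\lesssim D(t-b^2,t)+b^4 .
\]
By Lemma \ref{lem:elliptic} and Young's convolution inequality, for
$a\leq a'\leq b'\leq b$ we have
\begin{equation}
\label{eq:gap}
\mu_t(\Omega(a',b'))\lesssim(a/a')^3+(b'/b)^3+D(t-b^2,t)+b^4 .
\end{equation}
\end{step}

\begin{step}[The concentration retains its energy]
Suppose that $t'\geq R^2$, that $\ell\leq R_2$, and that \eqref{eq:heavy} holds
for all $t\in[t',t_*]$. We claim that there is a constant $L\geq1$, independent
of $E_0$, such that
\begin{equation}
\label{eq:retain}
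\mu_t(B_{L\ell})\geq\mathfrak m-\eps/2\quad\text{for all }t\in[t',t_*].
\end{equation}
Apply \eqref{eq:rough} on $\Omega(4\ell,R/2)$. It gives
\[
R_1^{-1}\|F\|_{R_1}\lesssim R_1^{1/2}R^{-3/2}+\|\dot A\|_{L^2(X)}
=(1+T)^{-1/2}+\|\dot A\|_{L^2(X)} .
\]
Take $\varphi=\chi(r/R_1)$ in \eqref{eq:weighted}, and use
$2\langle u,\dot A\rangle\leq|J|^2$ and \eqref{eq:morrey}. We obtain
\[
\mu_{t_*}(B_{R_1})-\mu_t(B_{2R_1})\lesssim R_1^2(1+T)+\sqrt\delta+\delta .
\]
Hence $\mu_t(B_{2R_1})\geq\mathfrak m-\eps/4$ for small $\delta$ and $R_0$. If
$L\ell<2R_1$, then \eqref{eq:gap} with $b=R/2$ gives
\[
\mu_t(\Omega(L\ell,2R_1))\lesssim L^{-3}+\delta+R^4 .
\]
This is at most $\eps/4$ for large $L$ and small $\delta$ and $R_0$, which proves
\eqref{eq:retain}. No further condition on $\delta$ will be imposed.
\end{step}

\begin{step}[A sequence of scales and times]
Let $M\geq2L$ be a constant, depending on $E_0$, to be fixed below. Set
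$\ell_j=M^jR'$ and $y_j=\log(R/\ell_j)$ for $0\leq j\leq n$, where $n$ is the
largest integer with $\ell_n\leq R_2$. Let
\[
t_j:=\max\{t\in[0,t_*]:\mu_t(B_{\ell_j})\leq\mathfrak m-\eps\}.
\]
For $t\leq R^2$ we have $\mu_t(B_R)\leq\eps<\mathfrak m-\eps$. Thus the times
$t_j$ exist and obey $R^2\leq t_n\leq\dots\leq t_0<t_*$. By continuity,
\begin{equation}
\label{eq:exit}
\mu_{t_j}(B_{\ell_j})=\mathfrak m-\eps .
\end{equation}
Inequalities \eqref{eq:heavy} and \eqref{eq:retain} hold with $\ell=\ell_j$ on
$[t_j,t_*]$. In particular, the annulus $\Omega(\ell_j,L\ell_j)$ has energy at
least $\eps/2$ at time $t_j$, and so
\begin{equation}
\label{eq:lower}
\int_{B_{L\ell_j}}r^2|F(t_j)|^2\geq\frac\eps2\ell_j^2 .
\end{equation}
\end{step}

\begin{step}[Each change of scale costs time or energy]
Write $\tau_j=t_{j-1}-t_j$ and $D_j=D(t_j,t_{j-1})$. We claim that there is a
constant $\kappa=\kappa(E_0)>0$ such that
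\begin{equation}
\label{eq:cost}
y_j\big(D_j+4\tau_j/R^2\big)>\kappa\quad\text{for }1\leq j\leq n .
\end{equation}
Let $\Lambda$ and $\kappa$ be given by Proposition \ref{prop:moment} for
$\theta=\min\{1/L,\eps/128\}$. We shall next choose $M$, then a large constant
$\Lambda_1$, and finally decrease $\kappa$ and $R_0$. Suppose that
\eqref{eq:cost} fails for some $j$, so that $D_j\leq\kappa$. Set
$b=\Lambda_1\ell_j$.

Assume first that $\tau_j\leq b^2$. Since $\ell_j/2\geq L\ell_{j-1}$,
inequalities \eqref{eq:speed} and \eqref{eq:retain} give
\[
\mu_{t_j}(B_{\ell_j})\geq\mathfrak m-\frac\eps2
-C\big(\kappa+\Lambda_1\sqrt{E_0\kappa}+\Lambda_1^2\ell_j^4\big).
\]
This contradicts \eqref{eq:exit} when $\kappa$ and $R_0$ are small.

Hence $\tau_j>b^2$, and so $D(t_{j-1}-b^2,t_{j-1})\leq\kappa$. Apply
\eqref{eq:gap} at time $t_{j-1}$, with $a=4\ell_{j-1}$, to each dyadic annulus
between the radii $a$ and $4\Lambda\ell_j$. We find that
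\[
\int_{B_{4\Lambda\ell_j}}r^2|F(t_{j-1})|^2\lesssim
\ell_j^2\Big(\frac{E_0}{M^2}
+\Lambda^2\Big(\frac{\Lambda^3}{\Lambda_1^3}+\kappa+b^4\Big)\Big).
\]
Our choices of $M$, $\Lambda_1$, $\kappa$, and $R_0$ make the left-hand side at
most $\eps\ell_j^2/4$. By Step 1, the annulus $\Omega(4\ell_j,R/2)$ is a neck
throughout $[t_j,t_{j-1}]$. The failure of \eqref{eq:cost} implies
\eqref{eq:budget} for this neck. Proposition \ref{prop:moment} therefore yields
\[
\int_{B_{L\ell_j}}r^2|F(t_j)|^2\leq\frac\eps4\ell_j^2+16\theta\ell_j^2
<\frac\eps2\ell_j^2 .
\]
This contradicts \eqref{eq:lower} and proves the claim.
\end{step}

\begin{step}[Summation]
The intervals $[t_j,t_{j-1}]$ have disjoint interiors and $y_j=y_0-j\log M$. By
\eqref{eq:cost},
\[
\frac\kappa{\log M}\log\frac{y_0}{y_n}\leq\sum_{j=1}^n\frac\kappa{y_j}
\leq\delta+\frac{4T}{R^2}.
\]
We also have $y_n\leq\log(MR/R_2)\lesssim_{E_0}(1+T)/R^2$. Consequently,
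\[
\log(1/R')=y_0+\log(1/R)\leq\exp\big(C(1+T)/R^2\big),
\]
where $C$ depends on $E_0$ but not on $C_5$. This contradicts the definition of
$R'$ when $C_5>C$.
\end{step}

This completes the proof of Proposition \ref{prop:loss}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{mainthm:estimate}]
We rescale so that Hypothesis \ref{hyp:normal} holds. This affects only the
constant $C$ in \eqref{eq:tower}.

Consider first a time interval, translated to $[0,T']$, on which
$D(0,T')\leq\delta$. Let $H=\sup_Xh(0)$. By \eqref{eq:h} and the maximum
principle, $h\leq2H$ for a time comparable to $1/H$. Hence there is a constant
$c=c(E_0)>0$ such that, for every $R\leq cH^{-1/2}$ and $t\leq\min\{T',R^2\}$, we
have $h(t)\leq2H$ and $\mu_t(B_R(x))\leq\eps$. We may assume that
$c\leq\min\{R_0,\varrho_0\}$.

Starting from $R=cH^{-1/2}$, apply Proposition \ref{prop:loss} repeatedly. Since
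$\mathfrak m\leq E_0$, after at most $1+8E_0/\eps$ steps we reach a radius $R$
with $\mathfrak m(R)\leq3\eps\leq\eps_0$. Lemma \ref{lem:regularity} gives
$h\lesssim R^{-2}$ for $t\geq R^2$, while $h\leq2H$ at earlier times.

If $z\geq\max\{5,C_5(1+T')\}$ and $1/R\leq z$, then
$1/R'\leq\exp\exp(z^3)\leq\exp_3(z)$. It follows that there are an integer
$n\lesssim E_0$ and a constant $C=C(E_0)$ such that
\[
\sup_{X\times[0,T']}h\leq\exp_n(z)\quad\text{whenever }z\geq\max\{H,C(1+T')\}.
\]

By \eqref{eq:energy}, any interval $[0,t]$ is a union of at most
$1+E_0/\delta\lesssim E_0^2$ consecutive intervals, on each of which the
dissipation is at most $\delta$. Applying the preceding bound to each in turn
gives \eqref{eq:tower} with $N\lesssim E_0^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:global}]
If $T<\infty$ and $\Phi$ is bounded, then Theorem \ref{mainthm:estimate} bounds
$|F|+|\nabla\Phi|$ on $X\times[0,T)$. This contradicts Lemma \ref{lem:short}. If
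\eqref{eq:confining} holds, then \eqref{eq:Phi2} gives
$(\partial_t+\Delta)|\Phi|^2\leq2c(1+|\Phi|^2)$. By the maximum principle, $\Phi$
is bounded on every finite time interval, and so $T=\infty$.
\end{proof}

\appendix

\section{Convergence in the absence of bubbling}
\label{sec:appendix}

The argument below is due to Simon \cite{Simon}; see \cite{Rade,Feehan} for pure
Yang--Mills flow. We use the following consequence of
\cite[Theorem 4 and Corollary 7]{FM}. If $(A_\infty,\Phi_\infty)$ is a smooth
critical point of the energy function in Corollary \ref{maincor:convergence},
then there are a $C^1$ neighborhood $\mathscr U$ of it and constants $Z>0$ and
$\vartheta\in[1/2,1)$ such that
\begin{equation}
\label{eq:LS}
\|\operatorname{grad}\sE(A,\Phi)\|_{L^2(X)}\geq
Z|\sE(A,\Phi)-\sE(A_\infty,\Phi_\infty)|^\vartheta
\end{equation}
for all smooth pairs $(A,\Phi)\in\mathscr U$.

\begin{proof}[Proof of Corollary \ref{maincor:convergence}]
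Since $s<0$, the maximum principle bounds $\Phi$ uniformly in time. The solution
is global by Theorem \ref{mainthm:global}, and we may assume Hypothesis
\ref{hyp:normal}. The two alternatives are clearly exclusive.

Suppose that alternative (2) fails. Then there are a radius $\varrho>0$ and times
$t_n\to\infty$ such that $\mu_{t_n}(B_\varrho(x))\leq\eps_0/2$ for all $x\in X$.
The dissipation on $[t_n-1,\infty)$ tends to zero. After decreasing $\varrho$,
Lemmas \ref{lem:local} and \ref{lem:regularity} give a uniform bound for $h$ on
intervals of fixed length centered at $t_n$.

The velocity $v=\partial_t(A,\Phi)$ solves the linearization of \eqref{eq:flow}
and is $L^2$-orthogonal to the gauge orbit. It therefore solves a linear,
strictly parabolic system. For a small fixed $c>0$, and as long as $h$ is
uniformly bounded on $[t-2c,t]$, interior estimates give
\begin{equation}
\label{eq:smoothing}
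\sup_X|\nabla^kv(t)|\leq C_k\int_{t-c}^t\|v\|_{L^2(X)}\quad\text{for all }k\geq0 .
\end{equation}
By Uhlenbeck's compactness theorem \cite{Uhl} and \eqref{eq:smoothing}, we can
pass to a subsequence and apply time-independent gauge transformations so that
the solution on $[t_n-c,t_n]$ converges smoothly to a critical point
$(A_\infty,\Phi_\infty)$. Its energy $\sE_\infty$ is the limit of the energy along
the flow.

While the transformed solution remains in $\mathscr U$, the function $h$ is
bounded and \eqref{eq:LS} gives
\[
-\frac d{dt}(\sE-\sE_\infty)^{1-\vartheta}\geq Z(1-\vartheta)\|v\|_{L^2(X)} .
\]
(If $\sE=\sE_\infty$ at some time, then the solution is constant thereafter.)
Thus the $L^2$ length of the trajectory from time $t_n-c$ until it first leaves
$\mathscr U$ tends to zero as $n\to\infty$. By \eqref{eq:smoothing}, the same is
true of its $C^1$ length from time $t_n$. For large $n$, the trajectory therefore
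never leaves $\mathscr U$. By \eqref{eq:smoothing} and induction on $k$, it has
finite length in every $C^k$ norm. It converges smoothly to a critical point, and
alternative (1) holds.
\end{proof}

\end{document}
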